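\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ab}{\mathbf{ab}}
\newcommand{\Ab}{\mathbf{Ab}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Emb}{\mathrm{Emb}}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{The polynomial layers of the stable integral homology\\ of Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

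\begin{document}
\maketitle

\begin{abstract}
The integral chain complex of the stable Torelli group of surfaces has a canonical tower of polynomial approximations. We prove that this tower converges, and we determine each of its layers, with its symplectic action, in terms of the Madsen--Tillmann spectrum and of functor homology over free abelian groups. No prime is inverted and the homological degree is arbitrary. The result is an integral counterpart of the rational computation of Kupers and Randal-Williams.
\end{abstract}

\noindent{\em Keywords}: polynomial functors; Torelli groups; functor homology; Taylor towers.

\smallskip
\noindent{\em MSC 2020}: 18A25, 18F50, 20J06, 55P47, 57K20.

\section*{Introduction}

Eilenberg and Mac Lane \cite{EML} introduced polynomial functors in order to organise homology groups which are too complicated to be listed. Djament and Vespa \cite{DV} extended the notion to categories of hermitian spaces, and showed that a weakly polynomial functor of degree $n$ on such a category comes, modulo smaller degree, from the underlying additive category. They proposed to study the homology of congruence groups and of the groups $IA$ through its images in the subquotients of the polynomial filtration. For congruence groups, Djament \cite{D2} later determined the image in the highest subquotient.

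Here we treat the Torelli groups of surfaces, and all the layers of the filtration at once. This requires working with chain complexes. Let $\Gamma_g$ be the mapping class group of a surface of genus $g$ with one boundary component, $\HH_g$ the first homology of this surface, and $\I_g$ the kernel of $\Gamma_g\to G_g=Sp(\HH_g)$. We write $\Gamma$, $\HH$, $\I$, $G$ for the colimits over $g$.

The group $H_1(\I_g;\Z)$ was computed by Johnson \cite{J}. Rationally, Kupers and Randal-Williams \cite{KRW} computed the algebraic part of the stable cohomology under a finiteness assumption. Their result now describes all of the stable rational cohomology, by work of Minahan and Putman \cite{MP} in degree $2$ and of Gaifullin \cite{Ga} in general. Gaifullin also proved that $H_k(\I_g;\Z)$ is finitely generated for $g\geq k+2$. The method of \cite{KRW} rests on the semisimplicity of algebraic representations and on Borel's vanishing theorem. Both fail over $\Z$, and we know of no description of the integral homology in arbitrary degree.

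Our description uses three ingredients, none of which involves the Torelli group. Let $\MT=MTSO(2)$, and let $\ab$ be the category of free abelian groups of finite rank.
\begin{itemize}
\item By the Madsen--Weiss theorem \cite{MW}, there is a map $\Omega^\infty_0\MT\simeq B\Gamma^+\to BG^+$. We denote its homotopy fibre by $\Phi$.
\item For $A\in\ab$, let $BA$ be the pointed torus $K(A,1)$, and put
$$E(A)=\MT\wedge BA,\qquad L(A)=C_*\big(\tau_{\geq 1}E(A)\big).$$
Let $L_r$ be the $r$-th homogeneous layer of $L$. If $Q(A)$ denotes the chain complex of the Eilenberg--Mac Lane spectrum of $A$, then
\begin{equation}\label{eq-L}
L_r\simeq\bigoplus_{j\geq 0}\big(Q[1]^{\otimes r}\big)_{h\Sigma_r}[2j-2]\qquad(r\geq 3).
\end{equation}
Proposition~\ref{pr-L} gives the correction needed for $r=1,2$. We set
\begin{equation}\label{eq-S}
S_n=\bigoplus_{m\geq 0}\Big(\bigoplus_{\substack{r_1+\dots+r_m=n\\ r_i\geq 1}}L_{r_1}\otimes\dots\otimes L_{r_m}\Big)_{h\Sigma_m}.
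\end{equation}
\item Let $\mathrm{Alt}(B)$ be the set of alternating forms on $B\in\ab$. The {\em contraction} of a complex of functors $F$ on $\ab$ is
$$\nabla F(A)=\Z[\mathrm{Alt}]\otimes^{\mathbf L}_{\ab}\big(F(A\oplus -)/F(A)\big).$$
\end{itemize}

Every complex $Y$ of $G$-modules has a universal approximation $Y\to T_nY$ by a complex whose homology has polynomial degree at most $n$ (\S\,\ref{ss-G}). The $n$-th {\em layer} $\Delta_nY$ is the fibre of $T_nY\to T_{n-1}Y$. If $F$ is homogeneous of degree $n$ on $\ab$, its {\em traceless part} is $F^\circ=\Delta_n(F(\HH))$.

\begin{thi}\label{th-main}
Let $X=C_*(\I;\Z)$, regarded as a complex of $G$-modules.
\begin{enumerate}
\item For every $n\geq 0$ there is an equivalence of complexes of $G$-modules
$$\Delta_nX\simeq C_*(\Phi)\otimes S_n^\circ .$$
\item The complex $S_n^\circ$ has a finite filtration whose quotients are the complexes $(\nabla^sS_n)(\HH)[-s]$, for $0\leq s\leq n$.
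\item The map $H_k(\I;\Z)\to H_k(T_nX)$ is an isomorphism for $n\geq 3k$. For $g$ large with respect to $k$, the group $H_k(\I_g;\Z)$ maps isomorphically onto the subgroup of $H_k(\I;\Z)$ fixed by the pointwise stabiliser of $\HH_g$ in $G$.
\end{enumerate}
\end{thi}

The action of $G$ on $C_*(\Phi)$ comes from the map $BG\to BG^+$, and is trivial on homology. The theorem gives, for each $k$, a finite equivariant spectral sequence which starts from
$$\bigoplus_{0\leq s\leq n\leq 3k}H_{*+s}\big(C_*(\Phi)\otimes(\nabla^sS_n)(\HH)\big)$$
and converges to $H_*(\I;\Z)$ in degrees $*\leq k$. We determine the layers completely, but not the differentials of this spectral sequence, and the bound on $g$ is not explicit. Rationally, the $j$-th summand of \eqref{eq-L} is $\Lambda^r(A)$ placed in degree $2j+r-2$. It corresponds to the twisted Miller--Morita--Mumford classes $\kappa_{e^j}(v_1\otimes\dots\otimes v_r)$ of \cite{KRW}.

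The proof has three steps. The first uses a derived version of the functor $\alpha$ of \cite[\S\,3]{DV}, parametrised by $BG^+$, which turns out to detect every layer. The idea of applying derived Kan extensions to the homology of congruence groups is due to Djament \cite{D2}. Recovering the homology of a kernel from twisted stable homology is also the strategy of \cite{KRW} and \cite{RW}, and our tower is modelled on Weiss's orthogonal calculus \cite{We}.

In the second step we compute $\alpha X$. Its values come from partial Torelli groups in the sense of Putman \cite{Pu}, whose stable homology is given by a theorem of Galatius and Randal-Williams \cite{GRW}. Taylor towers of spaces of surfaces in a background space are studied, for other purposes, by Aumonier \cite{Au}.

The third step is convergence. We deduce it from Gaifullin's theorems by a Nakayama type argument, whose key point is that the simple modules of $Sp_{2g}(\mathbb F_p)$ in characteristic $p$ are self-dual.

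\medskip
Section~\ref{s1} constructs the polynomial approximations. Section~\ref{s2} studies $\alpha$ and traceless parts. Section~\ref{s3} computes the layers of certain infinite loop spaces, and Section~\ref{s4} applies these results to Torelli groups.

\paragraph*{Notation.}
For a small category or a space $\mathcal C$, we write $\D(\mathcal C)$ for the $\infty$-category of functors from $\mathcal C$ to the derived $\infty$-category of $\Z$, and $\D(G)$ for $\D(BG)$. Tensor products, limits and colimits of complexes are derived. A complex is {\em $k$-connective} if its homology vanishes in degrees $<k$. The symbol $C_*$ denotes integral chains, on spaces or on spectra.

A {\em lattice} is an object of $\ab$ with a unimodular alternating form, and $\M$ is the category of lattices and isometric embeddings. An embedding $f:V\to V'$ has an adjoint $f^\dagger:V'\to V$. We restrict functors from $\ab$ to $\M^{op}$ along $f\mapsto f^\dagger$ without changing notation. If $F$ is a covariant functor on $\M$ or on $\ab$, then $F(\HH)$ is the colimit of the $F(V)$ over the sublattices $V\subset\HH$.

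We write $\HH_g=U_1\oplus\dots\oplus U_g$, where the $U_i$ are hyperbolic planes. For a sublattice $V\subset\HH$, the subgroups of $G$ supported on $V$ and on $V^\perp$ are $G(V)$ and $G(V^\perp)$. Finally, $q:BG\to K=BG^+$ is the plus construction. The space $K$ is simply connected.

\section{Polynomial approximations}\label{s1}

\subsection{Functors on $\ab$}

We recall the Taylor tower on an additive category (see \cite{JM}). An object of $\D(\ab)$ has {\em degree $\leq n$} if its homology functors are polynomial of degree $\leq n$. Let $\bar P_A$ be the reduced part of $\Z[\mathrm{Hom}(A,-)]$. The projective functor $\bar P_{A_0}\otimes\dots\otimes\bar P_{A_n}$ corepresents the cross effect $cr_{n+1}(-)(A_0,\dots,A_n)$. Let $\K_n$ be the localising subcategory generated by these functors, and put $\K_{-1}=\D(\ab)$. The right orthogonal of $\K_n$ consists of the objects of degree $\leq n$. Hence there are natural fibre sequences
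$$F^{>n}\to F\to P_nF$$
with $F^{>n}\in\K_n$ and $P_nF$ of degree $\leq n$, and $P_n$ preserves colimits.

The fibre $D_nF$ of $P_nF\to P_{n-1}F$ is {\em $n$-homogeneous}: it has degree $\leq n$ and lies in $\K_{n-1}$. A map between objects of degree $\leq n$ which is an equivalence on $cr_n$ is an equivalence on $D_n$.

Since $\bar P_A\otimes\bar P_B$ is a summand of $\bar P_{A\oplus B}$, inspection of the generators gives
\begin{equation}\label{eq-ideal}
\K_{a-1}\otimes\K_{b-1}\subset\K_{a+b-1}\qquad(a,b\geq 0).
\end{equation}
In particular $\K_n$ is a tensor ideal. So if $R$ is a commutative algebra in $\D(\ab)$, the $P_nR$ form a tower of commutative $R$-algebras.

\subsection{Complexes of symplectic modules}\label{ss-G}

\begin{defi}
A {\em block} is a sublattice of genus at least $3$. For a block $V$, let $I_V$ be the augmentation ideal of $\Z[Sp(V)]$. A module over $G$, or over the symplectic group of a lattice, has {\em degree $\leq n$} if it is killed by $I_{V_0}\cdots I_{V_n}$ for all pairwise orthogonal blocks $V_0,\dots,V_n$. Only the zero module has degree $\leq -1$. A complex has degree $\leq n$ if its homology modules do.
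\end{defi}

The symplectic group of a block is perfect, so $I_{V_0}\cdots I_{V_n}$ is an idempotent ideal of $\Z[\prod_iSp(V_i)]$. The modules which it kills are therefore stable under {\em extensions}, as well as under subquotients, sums and products. We shall use this constantly.

If $F:\ab\to\Ab$ has degree $\leq n$, so do the modules $F(V)$ and $F(\HH)$. Indeed, $F(V)$ is the sum of the images of the $F(V\cap V_i^\perp)$, and $I_{V_i}$ kills the $i$-th image.

Let $t_i$ be the transvection along a basis vector of $U_i$, and put
$$\theta_n=(t_1-1)\cdots(t_{n+1}-1),\qquad \mathfrak a_n=\Z[G]\,\theta_n\,\Z[G].$$
A symplectic group is generated by the transvections along primitive vectors, so $I_{V_0}\cdots I_{V_n}$ is generated by conjugates of $\theta_n$. Thus a $G$-module has degree $\leq n$ if and only if $\mathfrak a_n$ kills it.

The next lemma relates this notion to that of \cite{DV}. For $W:\M\to\Ab$, let $\delta W(V)$ be the cokernel of $W(V)\to W(\HH_1\oplus V)$. By \cite[\S\,1]{DV}, the functor $W$ is weakly polynomial of degree $\leq n$ exactly when $(\delta^{n+1}W)(\HH)=0$.

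\begin{lm}\label{lm-weak}
A functor $W:\M\to\Ab$ is weakly polynomial of degree $\leq n$ if and only if the $G$-module $W(\HH)$ has degree $\leq n$.
\end{lm}

\begin{proof}
The group $(\delta^{n+1}W)(\HH)$ is the quotient of $W(\HH)$ by the images of the $W(U_i^\perp)$, for $1\leq i\leq n+1$. If it vanishes, $\theta_n$ kills $W(\HH)$.

Conversely, let $y$ come from $W(\HH_g)$, with $g>n$, and let $s_i$ exchange $U_i$ and $U_{g+i}$. The elements $s_1,\dots,s_{n+1}$ are supported on orthogonal blocks, so $\prod_i(1-s_i)y=0$. In the expansion of this product, a term involving $s_i$ comes from $W(U_i^\perp)$. Hence $y$ vanishes in the quotient.
\end{proof}

The complexes of degree $\leq n$ form an accessible subcategory of $\D(G)$ which is stable under limits, colimits and truncations. Its inclusion has a left adjoint $T_n$. This is the derived localisation associated with the idempotent ideal $\mathfrak a_n$; compare \cite{HS}. We denote by $Y^{>n}$ the fibre of $Y\to T_nY$, and by $\Delta_nY$ the fibre of $T_nY\to T_{n-1}Y$.

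\begin{lm}\label{lm-conn}
The functors $P_n$, $T_n$ and $(-)^{>n}$ preserve $k$-connective objects. If $Y\in\D(G)$ is $k$-connective, the image of $H_k(Y^{>n})\to H_k(Y)$ is $\mathfrak a_nH_k(Y)$.
\end{lm}

\begin{proof}
The complex $\tau_{<k}T_nY$ has degree $\leq n$ and receives only the zero map from $Y$, so it vanishes. Testing against modules placed in degree $k$ then shows that $H_k(T_nY)$ is the largest quotient of $H_k(Y)$ of degree $\leq n$. The assertions for $\D(G)$ follow, and the same argument applies to $\D(\ab)$.
\end{proof}

\section{Homogeneous complexes and traceless parts}\label{s2}

\subsection{The functor $\alpha$ and its right adjoint}

Put $\E=\D(\M^{op}\times K)$. Let $\E_n$ consist of the objects $N$ such that every $Sp(V)$-module $H_jN(V,\xi)$ has degree $\leq n$. Let ${}^\perp\E_n$ be its left orthogonal. Given $C\in\D(K)$ and $F\in\D(\M^{op})$, we write $C\otimes F\in\E$ for their external product.

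\begin{defi}
The functor $\alpha:\D(G)\to\E$ is given by
$$\alpha Y(V)=q_!\big(\Z[\Emb(V,\HH)]\otimes Y\big),$$
where $q_!$ is left Kan extension along $q$.
\end{defi}

Its right adjoint is $\rho N=\lim_{V\subset\HH}q^*N(V)$. The sublattices $\HH_g$ are cofinal, so there is a Milnor sequence
\begin{equation}\label{eq-milnor}
0\to{\lim_g}^1H_{j+1}N(\HH_g)\to H_j(\rho N)\to\lim_gH_jN(\HH_g)\to 0,
\end{equation}
which is equivariant for every $G_m$. Here and below we evaluate at the base point of $K$; this is harmless on homology, since $K$ is simply connected.

For a sublattice $V\subset\HH$, let $\V_V$ be the fibre of $BG(V^\perp)\to BG(V^\perp)^+$. It is an acyclic space whose fundamental group maps onto $G(V^\perp)$.

\begin{lm}\label{lm-alpha}
There is an isomorphism of $G(V)$-modules $H_*\alpha Y(V)\cong H_*(\V_V;Y)$, where $G(V)$ acts on the right-hand side through the coefficients. The map $H_*Y\to H_*\alpha Y(V)$ given by the unit is induced by the base point of $\V_V$.
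\end{lm}

\begin{proof}
We have $\Emb(V,\HH)=G/G(V^\perp)$. Hence $\alpha Y(V)$, as a functor on $BG(V)\times K$, is the Kan extension of the restriction of $Y$ along
$$BG(V)\times BG(V^\perp)\to BG(V)\times BG\to BG(V)\times K.$$
This map factors through $BG(V)\times BG(V^\perp)^+$. The inclusion $G(V^\perp)\subset G$ is a homology isomorphism, so the induced map $BG(V)\times BG(V^\perp)^+\to BG(V)\times K$ is a pointed equivalence over $BG(V)$. Both assertions follow.
\end{proof}

The second assertion below is a derived form of the comparison made in \cite[\S\,3]{DV}.

\begin{pr}\label{pr-unit}
Let $Y\in\D(G)$ be bounded below and of degree $\leq n$.
\begin{enumerate}
\item We have $\alpha Y\in\E_n$, and $\rho$ sends $\E_n$ to complexes of degree $\leq n$.
\item The cone of $Y\to\rho\alpha Y$ has degree $\leq n-1$. In particular, $\alpha Y=0$ implies $Y=0$.
\item Let $F\in\D(\ab)$ have degree $\leq n$, and let $C\in\D(K)$. The map $q^*C\otimes F(\HH)\to\rho(C\otimes F)$ given by orthogonal projections has a cone of degree $\leq n-1$.
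\end{enumerate}
\end{pr}

\begin{proof}
The first assertion follows from the spectral sequence
$$H_i(\V_V;H_jY)\Rightarrow H_{i+j}\alpha Y(V)$$
and from \eqref{eq-milnor}.

Fix $n$ orthogonal blocks $V_1,\dots,V_n$, and call a module {\em negligible} if $I_{V_1}\cdots I_{V_n}$ kills it. Let $V=\HH_g$ contain these blocks. For $M=H_jY$, the kernel of $M\to M_{G(V^\perp)}$ is the sum of the $I_{V_0}M$ over the blocks $V_0\subset V^\perp$. It is therefore negligible, and so is the homology of $\V_V$ with coefficients in it. Since $\V_V$ is acyclic, $M\to H_*(\V_V;M)$ has negligible kernel and cokernel. By the spectral sequence, the same holds for $H_*Y\to H_*\alpha Y(\HH_g)$. Negligible modules are stable under $\lim$ and $\lim^1$, so \eqref{eq-milnor} shows that the cone of the unit has negligible homology. As the blocks were arbitrary, this cone has degree $\leq n-1$. If $\alpha Y=0$, descending induction on $n$ gives $Y=0$.

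For the last assertion, the fibre of $F(\HH)\to F(\HH_g)$ is the value at $\HH_g$ of $A\mapsto F(A\oplus\HH_g^\perp)/F(A)$, which has degree $\leq n-1$. Its homology is negligible, and remains so after tensoring with $C$. We conclude by \eqref{eq-milnor} as before.
\end{proof}

By adjunction, the first assertion has the following consequence.

\begin{cor}\label{cor-refl}
If $Y\in\D(G)$ is bounded below, then $\alpha(Y^{>n})\in{}^\perp\E_n$ and $\alpha T_nY\in\E_n$.
\end{cor}

\subsection{A cancellation result}

The next statement is in the line of the cancellation results of Pirashvili and Scorichenko (see \cite{D1}). The category $\M$ has no diagonal $V\to V\oplus V$. We use instead the diagonal $V\to V\oplus\bar V\oplus V$, where $\bar V$ is $V$ with the opposite form.

\begin{pr}\label{pr-cancel}
If $F\in\K_n$ and $C\in\D(K)$, then $C\otimes F\in{}^\perp\E_n$.
\end{pr}

\begin{proof}
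We may assume that $n\geq 0$ and $F=\bar P_{A_0}\otimes\dots\otimes\bar P_{A_n}$. Mapping complexes in $\E$ are limits over $K$ of mapping complexes in $\D(\M^{op})$. Using the Postnikov tower of the target, it suffices to prove that $\mathrm{Ext}^*_{\M^{op}}(F,N)=0$ for every $N:\M^{op}\to\Ab$ whose values have degree $\leq n$.

Consider the endofunctor of $\M$ given by
$$\sigma V=\bigoplus_{i=0}^n\big(V\oplus V\oplus\HH_3\big)\ \oplus\ \bar V^{\oplus n}.$$
Let $j_i:V\to\sigma V$ be the inclusion of the first copy of $V$ in the $i$-th bracket, and let $s_i$ exchange the two copies in that bracket. Let $d:V\to\sigma V$ be the diagonal map into the $n+1$ first copies and the $n$ copies of $\bar V$. This map is a natural {\em isometric} embedding.

The formula $\phi=d^*\circ\prod_i(1-s_i^*)$ defines a natural transformation $\sigma^*\to\mathrm{Id}$ between exact endofunctors of the category of functors $\M^{op}\to\Ab$. The brackets are orthogonal blocks, so $\phi_N=0$.

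On the other hand, $\bigotimes_i\bar P_{A_i}(j_i):F\to\sigma^*F$ is a section of $\phi_F$. Indeed, put $s_J=\prod_{i\in J}s_i$. Then $d^\dagger s_Jj_i$ is the identity if $i\notin J$, and is zero if $i\in J$. The functors $\bar P_{A_i}$ are reduced, so only $J=\emptyset$ contributes.

For $x\in\mathrm{Ext}^*(F,N)$ we obtain $x\circ\phi_F=\phi_N\circ\sigma^*x=0$, whence $x=0$.
\end{proof}

\begin{pr}\label{pr-recog}
Let $Y\in\D(G)$ have degree $\leq n$, let $F\in\D(\ab)$ be $n$-homogeneous, and let $C\in\D(K)$. Suppose that $Y$ is bounded below and that $\alpha Y\simeq C\otimes F$. Then $Y\simeq q^*C\otimes F^\circ$.
\end{pr}

\begin{proof}
In the fibre sequence $\alpha(Y^{>n-1})\to\alpha Y\to\alpha T_{n-1}Y$, the first two terms lie in ${}^\perp\E_{n-1}$ and the third lies in $\E_{n-1}$. So the third term vanishes, and $T_{n-1}Y=0$ by Proposition~\ref{pr-unit}. By the same proposition, both maps
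$$Y\to\rho(C\otimes F)\leftarrow q^*C\otimes F(\HH)$$
become equivalences on applying $(-)^{>n-1}$. Thus $Y\simeq(q^*C\otimes F(\HH))^{>n-1}$.

The group $G$ acts trivially on the homology of $q^*C$. By the K\"unneth and universal coefficient sequences, both $q^*C\otimes-$ and its right adjoint preserve complexes of degree $\leq n-1$. Hence $q^*C\otimes-$ commutes with $(-)^{>n-1}$. Since $F^\circ=F(\HH)^{>n-1}$, this proves the proposition.
\end{proof}

\subsection{Traceless parts and functor homology}

Let $\A$ be the category of pairs $(B,\beta)$, where $B\in\ab$ and $\beta$ is any alternating form on $B$. Its morphisms are the linear maps which preserve the forms. Let $u:\A\to\ab$ be the forgetful functor, so that $\colim_\A u^*F=\Z[\mathrm{Alt}]\otimes_{\ab}F$. We need the symplectic case of the main theorem of \cite{D1}, which extends \cite{DV1}.

\begin{thm}[Djament]\label{th-dja}
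For every polynomial functor $F:\ab\to\Ab$, the map
$$C_*\big(G;F(\HH)\big)\to C_*(G)\otimes\colim_\A u^*F$$
induced by the functors $BG_g\to BG\times\A$ is an equivalence.
\end{thm}

\begin{pr}\label{pr-trace}
If $F\in\D(\ab)$ is $n$-homogeneous and bounded below, then $F^\circ$ has a finite filtration with quotients $(\nabla^sF)(\HH)[-s]$, for $0\leq s\leq n$.
\end{pr}

\begin{proof}
Let $A\in\ab$, and choose any alternating form $\omega$ on $A$. The functor $\A\to u/A$ which sends $(B,\beta)$ to $(A\oplus B,\omega\oplus\beta,\mathrm{pr}_A)$ has a left adjoint, namely $(B,\beta,f)\mapsto(B,\beta-f^*\omega)$. It is therefore cofinal, and for every $F'\in\D(\ab)$ we get
\begin{equation}\label{eq-cof}
u_!u^*F'(A)\simeq\colim_{(B,\beta)\in\A}F'(A\oplus B).
\end{equation}
Taking $\omega=0$, and using that $\A$ has an initial object, we identify the fibre of the counit $u_!u^*F'\to F'$ with $\nabla F'$. Note that $\nabla$ preserves connectivity and lowers the degree.

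For $N\in\D(\A)$, regard $u_!N$ as an object of $\E$ which is constant on $K$. The composite $N(\HH)\to(u_!N)(\HH)\to\rho(u_!N)$ has an adjoint
$$\lambda_N:\alpha\big(N(\HH)\big)\to u_!N.$$
We claim that $\lambda_N$ is an equivalence if $N=u^*F'$, with $F'$ bounded below and of finite degree. Both sides are exact in $F'$ and preserve connectivity, so we may assume that $F'$ is concentrated in degree $0$. As $K$ is simply connected, it suffices to check the claim after evaluating at $V$ and taking the colimit over $K$. Apply \eqref{eq-cof} with $\omega$ the form of $V$. The resulting map is
$$C_*\big(G(V^\perp);F'(V\oplus V^\perp)\big)\to C_*(K)\otimes\colim_{(B,\beta)}F'(V\oplus B),$$
which is the equivalence of Theorem~\ref{th-dja} for $F'(V\oplus-)$.

Let $z:\ab\to\A$ be the section of $u$ given by the zero form. Put $N_0=z_!F$, and let $N_{s+1}$ be the cone of the unit $N_s\to u^*u_!N_s$. The functor $u_!$ turns this unit into a section of the counit. By induction, $u_!N_s\simeq\nabla^sF$; in particular $u_!N_{n+1}=0$.

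Let $N$ be the cone of the composite $N_{n+1}[-n-1]\to N_0$. Then $u_!N\simeq F$, and $N$ has a finite filtration with quotients $u^*\nabla^sF[-s]$, for $0\leq s\leq n$. Hence $N(\HH)$ is bounded below and of degree $\leq n$, and $\alpha(N(\HH))\simeq F$ by the claim. Proposition~\ref{pr-recog} gives $N(\HH)\simeq F^\circ$.
\end{proof}

\section{Layers of infinite loop spaces}\label{s3}

\subsection{The general formula}

In this subsection and the next, $E'$ is any functor from $\ab$ to $1$-connective spectra such that $E'(0)=0$. We put $L=C_*(E')$, $L_r=D_rL$ and $R=C_*(\Omega^\infty E')$. Then $R$ is an augmented commutative algebra. Its augmentation ideal $\bar R$ is $1$-connective, and both $\bar R$ and $L$ lie in $\K_0$.

We use the Goodwillie tower $(\Pi_m)$ of $\Sigma^\infty\Omega^\infty E'$. Its layers are the spectra $(E'^{\wedge m})_{h\Sigma_m}$, and the connectivity of $\Sigma^\infty\Omega^\infty E'\to\Pi_m$ tends to infinity with $m$ \cite{AK}. Moreover, there is a natural map $\Pi_m\to(E'^{\wedge m})^{h\Sigma_m}$ whose restriction to the $m$-th layer is the norm \cite{Ku}. The next statement is a form of the chain rule.

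\begin{pr}\label{pr-chain}
The layer $D_nR$ is equivalent to the complex $S_n$ defined by \eqref{eq-S}.
\end{pr}

\begin{proof}
The case $n=0$ is clear, so let $n\geq 1$. Filter $L$ by the $L^{>r-1}$, and give $L^{\otimes m}$ the product filtration. Its $n$-th term lies in $\K_{n-1}$ by \eqref{eq-ideal}, and its $n$-th graded piece has degree $\leq n$. It is therefore the Taylor filtration, and we have $\Sigma_m$-equivariantly
$$D_n(L^{\otimes m})\simeq\bigoplus_{r_1+\dots+r_m=n}L_{r_1}\otimes\dots\otimes L_{r_m}.$$
It follows that $cr_nP_n(L^{\otimes m})$ is a sum indexed by the surjections $\{1,\dots,n\}\to\{1,\dots,m\}$. The group $\Sigma_m$ permutes these freely, so the norm map of $P_n(L^{\otimes m})$ is an equivalence on $cr_n$.

For $m>n$ we have $L^{\otimes m}\in\K_n$. Convergence and Lemma~\ref{lm-conn} then give $P_n\bar R\simeq P_nC_*(\Pi_n)$. We obtain maps
$$P_n\bar R\longrightarrow\prod_{m=1}^nP_n(L^{\otimes m})^{h\Sigma_m}\longleftarrow\bigoplus_{m=1}^nP_n(L^{\otimes m})_{h\Sigma_m}.$$
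The second is the sum of the norms. The first respects the finite filtrations by $m$ and induces the norms on graded pieces. Both are thus equivalences on $cr_n$, hence on $D_n$.
\end{proof}

\subsection{Torsors}

Let $J$ be a functor from $\M^{op}$ to spaces, with an action of $\Omega^\infty E'$ which makes each $J(V)$ a torsor. We do not assume that $J$ has a natural base point. Put $Z=C_*(J)$. This is an $R$-module in $\D(\M^{op})$, with an $R$-linear augmentation to $\Z$. A point of $J(V)$ gives an equivalence of augmented modules $R(V)\simeq Z(V)$. In particular $Z\otimes_R\Z\simeq\Z$.

\begin{pr}\label{pr-torsor}
Put $Z_n=Z\otimes_RP_nR$ and $Z^{>n}=Z\otimes_RR^{>n}$.
\begin{enumerate}
\item The fibre of $Z_n\to Z_{n-1}$ is equivalent to $D_nR$.
\item If $C\in\D(K)$ is bounded below, then $C\otimes Z_n\in\E_n$ and $C\otimes Z^{>n}\in{}^\perp\E_n$.
\end{enumerate}
\end{pr}

\begin{proof}
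The complex $\bar R\otimes_RD_nR$ is the realisation of a bar construction whose terms lie in $\K_n$, by \eqref{eq-ideal}. Hence the composite
$$D_nR\to\Z\otimes_RD_nR\to P_n(\Z\otimes_RD_nR)$$
is an equivalence. The augmentation of $Z$ gives a natural map
$$Z\otimes_RD_nR\to\Z\otimes_RD_nR\to P_n(\Z\otimes_RD_nR).$$
At each $V$, the choice of a point of $J(V)$ identifies it with the previous composite. This proves the first assertion, and shows that $C\otimes Z_n\in\E_n$.

Put $M_0=R^{>n}$ and $M_{s+1}=\bar R\otimes_RM_s$. Each $M_s$ is $s$-connective and lies in $\K_n$. The cone of $Z\otimes_RM_{s+1}\to Z\otimes_RM_s$ is
$$Z\otimes_R\Z\otimes_RM_s\simeq\Z\otimes_RM_s,$$
which is the restriction of an object of $\K_n$. Let $N\in\E_n$. By Proposition~\ref{pr-cancel}, the mapping complex from $C\otimes(Z\otimes_RM_s)$ to $N$ does not depend on $s$. If $N$ is bounded above, it vanishes by connectivity. The general case follows from $N\simeq\lim_j\tau_{\leq j}N$.
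\end{proof}

\subsection{The Madsen--Tillmann spectrum of a torus}

From now on $E'=\tau_{\geq 1}E$, where $E(A)=\MT\wedge BA$. The spectrum $\MT$ is $(-2)$-connective, with $\pi_{-2}=\Z$ and $\pi_{-1}=0$. So the only homotopy groups of $\tau_{\leq 0}E(A)$ are $\pi_{-1}=A$ and $\pi_0=\Lambda^2A$.

\begin{pr}\label{pr-L}
\begin{enumerate}
\item For $r\geq 1$ there is a fibre sequence
$$L_r\to\bigoplus_{j\geq 0}\big(Q[1]^{\otimes r}\big)_{h\Sigma_r}[2j-2]\to D_rC_*(\tau_{\leq 0}E),$$
whose last term vanishes for $r\geq 3$.
\item The complex $R^{>n}$ is $(k+1)$-connective if $n\geq 3k$.
\end{enumerate}
\end{pr}

\begin{proof}
We have $C_*(E(A))=C_*(\MT)\otimes\tilde C_*(BA)$, and the Thom isomorphism gives $C_*(\MT)\simeq\bigoplus_{j\geq 0}\Z[2j-2]$. The functor $Q$ is additive, hence $1$-homogeneous. Proposition~\ref{pr-chain}, applied to the suspended Eilenberg--Mac Lane spectrum, shows that the $r$-th layer of $A\mapsto\tilde C_*(BA)$ is $(Q[1]^{\otimes r})_{h\Sigma_r}$. As $C_*(\tau_{\leq 0}E)$ has degree $\leq 2$, the first assertion follows.

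Since $H_i(BA)=\Lambda^iA$, the functor $H_jL$ has degree $\leq j+2$. It vanishes for $j\leq 0$. Hence $H_k((L^{\otimes m})_{h\Sigma_m})$ vanishes for $m>k$, and otherwise has degree $\leq k+2m\leq 3k$. By the Goodwillie tower, $H_kR$ has degree $\leq 3k$. For $n\geq 3k$ we thus have $R^{>n}\simeq(\tau_{>k}R)^{>n}$, and Lemma~\ref{lm-conn} applies.
\end{proof}

\section{Application to Torelli groups}\label{s4}

\subsection{Computation of the layers}

We use the two-dimensional case of \cite[Theorem~1.5]{GRW}, for the tangential structure $BSO(2)\times B\to BO(2)$.

\begin{thm}[Galatius--Randal-Williams]\label{th-grw}
Let $B$ be a connected pointed space. Let $\mathcal N(B)$ be the moduli space of connected oriented surfaces bounding a fixed circle, with a map to $B$ which sends the boundary to the base point and is surjective on $\pi_1$. Stabilise by attaching handles mapped to the base point. Then the Pontryagin--Thom map
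$$\mathrm{hocolim}\big(\mathcal N(B)\to\mathcal N(B)\to\cdots\big)\longrightarrow\Omega^\infty(\MT\wedge B_+)$$
is acyclic.
\end{thm}

Let $C_\Phi\in\D(K)$ be the fibrewise chain complex of $\Omega_0^\infty\MT\to K$. The complex written $C_*(\Phi)$ in Theorem~\ref{th-main} is $q^*C_\Phi$.

\begin{pr}\label{pr-alphaX}
There is a torsor $J$ under $\Omega^\infty E'$ such that $\alpha X\simeq C_\Phi\otimes C_*(J)$.
\end{pr}

\begin{proof}
The complex $X$ is the Kan extension of $\Z$ along $B\Gamma\to BG$. So $\alpha X(V)$ is the fibrewise chain complex of $\Emb(V,\HH)_{h\Gamma}\to K$.

The space of maps from a surface of genus $g$ to $BV$, relative to the boundary, is equivalent to the set $\mathrm{Hom}(\HH_g,V)$. The assignment $f\mapsto f^\dagger$ identifies $\Emb(V,\HH_g)$ with one $\Gamma_g$-orbit of surjections in this set. The diffeomorphism group of the surface has contractible components, so $\Emb(V,\HH)_{h\Gamma}$ is a component of the source of the map in Theorem~\ref{th-grw}, for $B=BV$.

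The target of that map is $\Omega^\infty\MT\times\Omega^\infty E(V)$, and the Pontryagin--Thom construction is natural in the pointed space $B$. We obtain acyclic maps
$$\Emb(V,\HH)_{h\Gamma}\longrightarrow\Omega^\infty_0\MT\times J(V),$$
natural in $V\in\M^{op}$, where $J(V)$ is a component of $\Omega^\infty E(V)$. This component is a torsor under $\Omega_0^\infty E(V)=\Omega^\infty E'(V)$.

By naturality with respect to $0\to V$, the first coordinate is the projection to $B\Gamma$ followed by the Madsen--Weiss map. So these are maps over $K$. Acyclic maps are stable under base change, and the result follows by taking fibres over $K$.
\end{proof}

\begin{proof}[Proof of assertions 1 and 2 of Theorem~\ref{th-main}]
Put $Z=C_*(J)$, and consider the two fibre sequences
$$\alpha(X^{>n})\to\alpha X\to\alpha T_nX,\qquad C_\Phi\otimes Z^{>n}\to C_\Phi\otimes Z\to C_\Phi\otimes Z_n.$$
Their middle terms agree by Proposition~\ref{pr-alphaX}. By Corollary~\ref{cor-refl} and Proposition~\ref{pr-torsor}, both have their first term in ${}^\perp\E_n$ and their last term in $\E_n$. They are therefore canonically equivalent, compatibly as $n$ varies. Using Propositions~\ref{pr-chain} and~\ref{pr-torsor}, we get
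\begin{equation}\label{eq-key}
\alpha(X^{>n})\simeq C_\Phi\otimes Z^{>n},\qquad\alpha\Delta_nX\simeq C_\Phi\otimes S_n.
\end{equation}
Proposition~\ref{pr-recog} now gives assertion~1, and Proposition~\ref{pr-trace} gives assertion~2.
\end{proof}

\subsection{Convergence}

The groups $H_k(\I_g;\Z)$ define a functor $W_k:\M\to\Ab$ with $W_k(\HH)=H_k(X)$; see \cite{Pa,MPW}. Any functor $W$ on $\M$ restricts to the FI-module $S\mapsto W(\HH_1^{\oplus S})$. We shall use the following results.
\begin{enumerate}
\item[(a)] For $g\geq k+2$, the group $W_k(\HH_g)$ is finitely generated, and it is killed by $(t-1)^{k+1}$ for every transvection $t$ \cite{Ga}.
\item[(b)] A functor $W:\M\to\Ab$ has central stability homology groups $\tilde H_i(W)_g$, for $i\geq -1$. The group $\tilde H_{-1}(W)_g$ is the cokernel of $\mathrm{Ind}_{G_{g-1}}^{G_g}W(\HH_{g-1})\to W(\HH_g)$. There is a spectral sequence with $E^2_{i,j}=\tilde H_i(W_j)_g$, which converges to zero in a range of degrees tending to infinity with $g$ \cite{Pa,MPW}.
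\item[(c)] Suppose that, for some $m$ and all large $g$, we have $\delta^mW(\HH_g)=0$ and the maps $\delta^jW(\HH_g)\to\delta^jW(\HH_{g+1})$ are injective for $0\leq j<m$. Then, for each $i$, the group $\tilde H_i(W)_g$ vanishes for large $g$ \cite{MPW,MPP}.
\item[(d)] Finitely generated FI-modules over $\Z$ are noetherian \cite{CEFN}. A sufficiently large shift of such a module has a finite filtration by induced FI-modules \cite{Na}.
\item[(e)] For $g\geq 2$, the principal congruence subgroup of level $\ell$ of $G_g$ is generated by $\ell$-th powers of transvections \cite{Me}.
\end{enumerate}

For $m\leq g\leq\infty$, write $G_{m,g}=G_g\cap G(\HH_m^\perp)$.

\begin{lm}\label{lm-move}
Let $N$ be a $G_g$-module generated by a subgroup $B$ of $N^{G_{d,g}}$. If $g\geq m+2d$, then $N$ is generated over $G_{m,g}$ by $\Z[G_{m+2d}]B$.
\end{lm}

\begin{proof}
Let $\gamma\in G_g$. The projection of $\gamma\HH_d$ to $\HH_m^\perp$ is spanned by $2d$ vectors. Treating these one at a time, we find $\eta\in G_{m,g}$ such that $\eta\gamma\HH_d\subset\HH_{m+2d}$. Then $\eta\gamma$ agrees on $\HH_d$ with some $\gamma'\in G_{m+2d}$, so $\gamma b=\eta^{-1}\gamma'b$ for all $b\in B$.
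\end{proof}

\begin{lm}\label{lm-nak}
Let $M$ be a $G$-module generated by a subgroup $B$ of $M^{G_{e,\infty}}$. Suppose that, for all $g\geq e$, the module $M_g=\Z[G_g]B$ is finitely generated over $\Z$ and transvections act unipotently on it. If the coinvariants $M_{G_{e,\infty}}$ vanish, then $M=0$.
\end{lm}

\begin{proof}
For $g\geq 3e$, Lemma~\ref{lm-move} shows that $M_{3e}$ maps onto $(M_g)_{G_{e,g}}$. The colimit over $g$ of these coinvariants is zero, and $M_{3e}$ is finitely generated. Hence $(M_g)_{G_{e,g}}=0$ for some $g\geq\max(3e,2)$.

Suppose that $B\neq 0$. Then $M_g$ has a simple quotient $N$ which is a finite $\mathbb F_p$-vector space, for some prime $p$. Transvections act on $N$ with order dividing some power $p^a$, so by (e) the action factors through $Sp_{2g}(\Z/p^a)$. A normal $p$-subgroup acts trivially on a simple module in characteristic $p$. So $N$ is a simple $\mathbb F_p[Sp_{2g}(\mathbb F_p)]$-module.

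Such a module is self-dual. Indeed, it is the restriction of a simple highest weight module \cite{St}, and $-1$ belongs to the Weyl group. Now the image of $B$ generates $N$, so $N$ has nonzero invariants under $G_{e,g}$. By self-duality it has nonzero coinvariants, a contradiction.
\end{proof}

\begin{pr}\label{pr-poly}
For every $k$, the module $W_k(\HH)$ has degree $\leq 3k$, and the part of the FI-module $W_k$ in cardinalities $\geq k+2$ is finitely generated.
\end{pr}

\begin{proof}
We argue by induction on $k$, the case $k=0$ being clear.

By the induction hypothesis and noetherianity, the functors $W_j$ with $j<k$ satisfy the assumption of (c). The spectral sequence of (b) then shows that $\tilde H_{-1}(W_k)_g=0$ for large $g$. So there is $d\geq k+2$ such that, for all $g\geq d$, the $G_g$-module $W_k(\HH_g)$ is generated by the image of $W_k(\HH_d)$. Put
$$n=3k,\qquad m=n+1,\qquad e=m+2d,\qquad M=\mathfrak a_nW_k(\HH).$$

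By induction, $\tau_{<k}X$ has degree $\leq n$, so $X^{>n}\simeq(\tau_{\geq k}X)^{>n}$. By Lemma~\ref{lm-conn}, this complex is $k$-connective and $M$ is a quotient of $H_k(X^{>n})$. On the other hand, $Z^{>n}(V)\simeq R^{>n}(V)$ for each $V$. So $\alpha(X^{>n})$ is $(k+1)$-connective, by \eqref{eq-key} and Proposition~\ref{pr-L}. Lemma~\ref{lm-alpha} gives
$$H_k(X^{>n})_{G_{e,\infty}}\cong H_k\alpha(X^{>n})(\HH_e)=0,$$
and therefore $M_{G_{e,\infty}}=0$.

By Lemma~\ref{lm-move}, $W_k(\HH)$ is generated over $G_{m,\infty}$ by the image $B_0$ of $W_k(\HH_e)$. The element $\theta_n\in\Z[G_m]$ commutes with $G_{m,\infty}$, so the $G$-module $M$ is generated by $B=\theta_nB_0$. This subgroup is fixed by $G_{e,\infty}$, and $\Z[G_g]B$ lies in the image of $W_k(\HH_g)$ for $g\geq e$. By (a), Lemma~\ref{lm-nak} applies. Hence $M=0$, that is, $W_k(\HH)$ has degree $\leq n$.

By Lemma~\ref{lm-weak}, $(\delta^mW_k)(\HH)=0$. For $g\geq e$, consider the quotient $\delta^mW_k(\HH_g\cap\HH_m^\perp)$ of $W_k(\HH_g)$. By Lemma~\ref{lm-move}, it is generated over $G_{m,g}$ by the image of $W_k(\HH_e)$. The latter group is finitely generated and dies in the colimit, so the quotient vanishes for large $g$. For such $g$, the group $W_k(\HH_g)$ is spanned by the images of the $W_k(\HH_g\cap U_i^\perp)$, for $i\leq m$. Together with (a), this proves finite generation over FI.
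\end{proof}

\begin{proof}[Proof of assertion 3 of Theorem~\ref{th-main}]
For $n\geq 3k$, Proposition~\ref{pr-poly} gives $X^{>n}\simeq(\tau_{>k}X)^{>n}$. This complex is $(k+1)$-connective, so $H_k(X)\cong H_k(T_nX)$.

For an induced FI-module, the value on $\{1,\dots,g\}$ maps isomorphically onto the part of the colimit fixed by the finitely supported permutations of $\{g+1,g+2,\dots\}$. This property passes to extensions. By (d), it holds for $W_k$ when $g$ is large. These permutations lie in $G(\HH_g^\perp)$, and this group fixes the image of $W_k(\HH_g)$. Hence $W_k(\HH_g)\cong W_k(\HH)^{G(\HH_g^\perp)}$.
\end{proof}

To conclude, we read off the highest subquotient of each homology group, which is the invariant considered in \cite{DV}.

\begin{cor}
The functor $W_k$ is weakly polynomial of degree exactly $3k$. Modulo $G$-modules of degree $<3k$, there is an isomorphism $H_k(\I;\Z)\cong\Lambda^k(\Lambda^3\HH)$.
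\end{cor}

\begin{proof}
Modulo degree $<3k$, Theorem~\ref{th-main} gives
$$H_k(X)\cong H_k(\Delta_{3k}X)\cong H_k\big(C_*(\Phi)\otimes S_{3k}(\HH)\big).$$
The complex $L_r$ is $\max(1,r-2)$-connective, and $\max(1,r-2)\geq r/3$, with equality only for $r=3$. So $S_{3k}$ is $k$-connective, and its homology in degree $k$ comes from the summand $(L_3^{\otimes k})_{h\Sigma_k}$. By \eqref{eq-L}, this homology is the group of coinvariants of $A^{\otimes 3k}$ under $\Sigma_3\wr\Sigma_k$, with the action twisted by the sign. It maps onto $\Lambda^k(\Lambda^3A)$, and this map is an isomorphism on $cr_{3k}$.

Finally, $\theta_{3k-1}$ does not kill $\Lambda^k(\Lambda^3\HH)$, as one sees on a monomial with one suitable basis vector from each of $U_1,\dots,U_{3k}$. The assertion on the degree follows from Lemma~\ref{lm-weak}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AK} S. Ahearn and N. Kuhn, Product and other fine structure in polynomial resolutions of mapping spaces, {\em Algebr. Geom. Topol.} 2 (2002).
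\bibitem{Au} A. Aumonier, The moduli space of maps from hypersurfaces and its Goodwillie tower, arXiv:2610.28809.
\bibitem{CEFN} T. Church, J. Ellenberg, B. Farb and R. Nagpal, FI-modules over Noetherian rings, {\em Geom. Topol.} 18 (2014).
\bibitem{D1} A. Djament, Sur l'homologie des groupes unitaires \`a coefficients polynomiaux, {\em J. K-Theory} 10 (2012).
\bibitem{D2} A. Djament, On stable homology of congruence groups, arXiv:1707.07944.
\bibitem{DV1} A. Djament and C. Vespa, Sur l'homologie des groupes orthogonaux et symplectiques \`a coefficients tordus, {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).
\bibitem{DV} A. Djament and C. Vespa, Foncteurs faiblement polynomiaux, arXiv:1308.4106.
\bibitem{EML} S. Eilenberg and S. Mac Lane, On the groups $H(\Pi,n)$, II, {\em Ann. of Math.} 60 (1954).
\bibitem{Ga} A. Gaifullin, Finite generation, algebraicity, and representation stability for homology of Torelli groups, arXiv:2606.13517.
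\bibitem{GRW} S. Galatius and O. Randal-Williams, Homological stability for moduli spaces of high dimensional manifolds, II, {\em Ann. of Math.} 186 (2017).
\bibitem{HS} F. Hebestreit and P. Scholze, A note on higher almost ring theory, preprint, 2024.
\bibitem{JM} B. Johnson and R. McCarthy, Deriving calculus with cotriples, {\em Trans. Amer. Math. Soc.} 356 (2004).
\bibitem{J} D. Johnson, The structure of the Torelli group III, {\em Topology} 24 (1985).
\bibitem{Ku} N. Kuhn, Tate cohomology and periodic localization of polynomial functors, {\em Invent. Math.} 157 (2004).
\bibitem{KRW} A. Kupers and O. Randal-Williams, On the cohomology of Torelli groups, {\em Forum Math. Pi} 8 (2020).
\bibitem{MW} I. Madsen and M. Weiss, The stable moduli space of Riemann surfaces: Mumford's conjecture, {\em Ann. of Math.} 165 (2007).
\bibitem{Me} J. Mennicke, Zur Theorie der Siegelschen Modulgruppe, {\em Math. Ann.} 159 (1965).
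\bibitem{MPP} J. Miller, P. Patzt and D. Petersen, Representation stability, secondary stability, and polynomial functors, arXiv:1910.05574.
\bibitem{MPW} J. Miller, P. Patzt and J. Wilson, Central stability for the homology of congruence subgroups and the second homology of Torelli groups, {\em Adv. Math.} 354 (2019).
\bibitem{MP} D. Minahan and A. Putman, The second rational homology of the Torelli group, arXiv:2504.00211.
\bibitem{Na} R. Nagpal, {\em FI-modules and the cohomology of modular representations of symmetric groups}, thesis, University of Wisconsin--Madison, 2015.
\bibitem{Pa} P. Patzt, Central stability homology, {\em Math. Z.} 295 (2020).
\bibitem{Pu} A. Putman, Partial Torelli groups and homological stability, arXiv:1901.06624.
\bibitem{RW} O. Randal-Williams, Stable cohomology of congruence subgroups, arXiv:2203.01697.
\bibitem{St} R. Steinberg, Representations of algebraic groups, {\em Nagoya Math. J.} 22 (1963).
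\bibitem{We} M. Weiss, Orthogonal calculus, {\em Trans. Amer. Math. Soc.} 347 (1995).
\end{thebibliography}
\end{document}
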